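\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[total={170mm,239mm},includehead,includefoot,centering]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\scrD{{\mathcal D}}
\def\scrO{{\mathcal O}}
\def\scrP{{\mathcal P}}
\def\scrR{{\mathcal R}}
\def\scrS{{\mathcal S}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\eps{\varepsilon}
\def\wbar{{\overline w}}
\def\zbar{{\overline z}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\tr{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Distances in hyperbolic lattices}
\author{Claude}
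\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many points of a lattice orbit in hyperbolic $n$-space can lie at the same distance from an observer? We bound the moments of these multiplicities up to order $n$, for every lattice, orbit and observer. The exponents are optimal in each dimension, and are attained by arithmetic lattices. The same method gives the optimal exponent for the third moment of the multiplicities in the length spectrum of closed hyperbolic manifolds of dimension two and three. As a consequence, individual multiplicities are exponentially smaller than the error terms of Selberg, Lax--Phillips and Sarnak allow. For instance, a circle of radius $t$ about a given point carries $O(\e^{\eps t})$ points of a Fuchsian lattice orbit, and a closed hyperbolic surface has $O(\e^{(2/3+\eps)\ell})$ closed geodesics of length $\ell$.
\end{abstract}

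\maketitle

\section{Introduction}

Fix a lattice $\Gamma$ in the group $G$ of orientation-preserving isometries of hyperbolic space $\HH^n$, $n\ge2$, and an orbit $\wbar:=\Gamma w$. An observer at $z\in\HH^n$ assigns two polar coordinates to each point $u\ne z$ of the orbit, its distance $d(u,z)$ and its direction $\varphi_z(u)$. The directions are well understood. Marklof and Vinogradov \cite{MV} proved that those coming from a large shell of fixed width have limiting local statistics, with convergence of all moments; see \cite{BPZ,KK,RS} for the pair correlation. Much less is known about the distances, or equivalently about shells whose width shrinks exponentially. This paper treats the extreme case of width zero, that is, the multiplicities
\begin{equation}
r(\rho):=\#\{u\in\wbar : d(u,z)=\rho\}.
\end{equation}

These numbers are the jumps of the orbit counting function. Selberg (for $n=2$, see \cite{Iwaniec}) and Lax and Phillips \cite{LP} showed that
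\begin{equation}\label{eq:LP}
\sum_{\rho\le t}r(\rho)=M(t)+O\big(\e^{(n-2+\frac{2}{n+1}+\eps)t}\big),
\end{equation}
where $M(t)\asymp\e^{(n-1)t}$ is a continuous main term. Hence $r(t)$ is at most of the size of the error term. We know of no better published bound that holds for all $\Gamma$, $z$ and $w$. In dimension two the error term has recently been reduced by a power of $t$ for the modular group at certain Heegner points \cite{CCLR}, and by an exponential factor for cocompact groups at almost all pairs of points \cite{CD}.

Large multiplicities do occur. If $\Gamma$ is the group of integral automorphisms of a suitable quadratic form and $z,w$ are rational, there are only $O(\e^t)$ distinct distances up to $t$, and consequently
\begin{equation}\label{eq:lower}
\sum_{\rho\le t}r(\rho)^\beta\gg\e^{((n-2)\beta+1)t}\qquad(\beta\ge1).
\end{equation}
For a general lattice the distances are not confined to any such sparse set, and there is no formula for $r(\rho)$. Our main theorem says that, up to order $n$, no lattice has moments of larger exponential growth than these examples.

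\begin{thm}\label{th:main}
Let $\Gamma<G$ be a lattice and $z,w\in\HH^n$. Then, for every $1\le\beta\le n$ and $\eps>0$,
\begin{equation}\label{eq:main}
\sum_{\rho\le t}r(\rho)^\beta\ll\e^{((n-2)\beta+1+\eps)t}.
\end{equation}
If $n=2$, then $r(\rho)\ll\e^{\eps\rho}$, and \eqref{eq:main} holds for all $\beta\ge1$.
\end{thm}

Taking $\beta=n$, and then $\beta=2$ together with the Cauchy--Schwarz inequality, we obtain the following.

\begin{cor}\label{cor:main}
We have $r(\rho)\ll\e^{(n-2+\frac1n+\eps)\rho}$. For large $t$, the number of distinct distances $\rho\le t$ with $r(\rho)>0$ is $\gg\e^{(1-\eps)t}$.
\end{cor}

The same question arises for closed geodesics. Suppose $\Gamma$ is cocompact and torsion-free, and let $\mu(\ell)$ be the number of oriented closed geodesics of length $\ell$ in $\Gamma\backslash\HH^n$, primitive or not. On a surface, $\mu$ is always unbounded \cite{Randol}. It is of size about $\e^{\ell/2}$ on average for arithmetic surfaces, where this degeneracy shapes the statistics of the Laplace spectrum \cite{LS}. Exponential growth has also been found for some non-arithmetic surfaces \cite{BS,BCDT}. For general $\Gamma$, the published upper bounds known to us are those implied by the prime geodesic theorem. The exponent is $3/4$ for $n=2$ (Selberg, see \cite{Iwaniec}) and $5/3$ for $n=3$ (Sarnak \cite{Sarnak}; see also \cite{DM}). The recent improvements of that theorem in \cite{AR,LQ} are for arithmetic groups.

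\begin{thm}\label{th:lengths}
Let $n\in\{2,3\}$, and let $\Gamma<G$ be a torsion-free cocompact lattice. Then, for every $1\le\beta\le3$ and $\eps>0$,
\begin{equation}\label{eq:lengths}
\sum_{\ell\le t}\mu(\ell)^\beta\ll\e^{(\frac12(n-1)(\beta+1)+\eps)t}.
\end{equation}
In particular, $\mu(\ell)\ll\e^{(\frac23(n-1)+\eps)\ell}$.
\end{thm}

Here too the exponent in \eqref{eq:lengths} is attained by arithmetic groups. The table lists the exponents for an individual multiplicity, with $\eps$ omitted.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c}
 & from the error term & this paper & arithmetic average\\ \hline
$r(\rho)$, $n=2$ & $2/3$ & $0$ & $0$\\
$r(\rho)$, $n=3$ & $3/2$ & $4/3$ & $1$\\
$r(\rho)$, $n\ge4$ & $n-2+\frac2{n+1}$ & $n-2+\frac1n$ & $n-2$\\
$\mu(\ell)$, $n=2$ & $3/4$ & $2/3$ & $1/2$\\
$\mu(\ell)$, $n=3$ & $5/3$ & $4/3$ & $1$
\end{tabular}
\end{center}
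\medskip

These results fall short of the central problem in the subject, which is to improve the error terms themselves for all lattices. We control only their jumps. Moreover, while the moment bounds are optimal, the individual bounds are probably not, except in the first row of the table.

The proofs give some additional information:
\begin{itemize}[topsep=0.6ex,itemsep=0.7ex]
\item We bound the number of orbit points on any finite union of concentric spheres in terms of the number of spheres alone (Theorem \ref{th:large}).
\item In every dimension, the intersection of $n-1$ spheres of radius at most $t$, centered at linearly independent points of one orbit, contains $O(\e^{\eps t})$ points of another (Proposition \ref{prop:circles}).
\item For algebraic data, spheres may be replaced by shells of exponentially small width (Remark \ref{rem:shells}).
\end{itemize}

No spectral theory is used for the upper bounds. Instead we estimate in two ways an $(n-1)$-point correlation of the directions of the points lying on a given family of spheres. If there are many such points, the pigeonhole principle produces many tuples with nearby directions. On the other hand, a tuple with nearby directions has few possible shapes modulo $\Gamma$, and its shape confines the observer to a circle. Circles contain few orbit points by the divisor bound. This last step works for non-arithmetic and even transcendental data, because exact coincidences survive a specialization to a number field.

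Several of the ingredients are classical. Counting close pairs by a divisor bound is the idea of Linnik's basic lemma (cf.\ \cite{ELMV}), and the double count is of the type introduced by K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. The bound for integral points on conics is well known over $\ZZ$ (cf.\ \cite{VW}). Specialization is a standard device for finitely generated linear groups. The passage to a uniformly branching subset in Section \ref{sec:clusters} follows Bourgain \cite{Bourgain}.

Section \ref{sec:geometry} fixes the geometric notation. The arithmetic input is developed in Sections \ref{sec:conics} and \ref{sec:circles}, and the combinatorial input in Section \ref{sec:clusters}. Theorems \ref{th:main} and \ref{th:lengths} are proved in Sections \ref{sec:distances} and \ref{sec:lengths}. The Appendix verifies that their exponents are optimal.

\section{Hyperbolic geometry}\label{sec:geometry}

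Throughout, $m:=n-1$. Implied constants may depend on $\Gamma$, $z$, $w$, $\eps$ and on constants fixed in the statement at hand, but not on $t$.

We use the hyperboloid model. Let $\langle x,y\rangle:=x_0y_0-x_1y_1-\dots-x_ny_n$ on $\RR^{n+1}$. Then
\begin{equation}
\HH^n=\{x:\langle x,x\rangle=1,\ x_0>0\},\qquad\cosh d(x,y)=\langle x,y\rangle,
\end{equation}
and $G$ is the identity component of $\SO(1,n)$. We fix an origin $o\in\HH^n$. The form $-\langle\cdot,\cdot\rangle$ is positive definite on $z^\perp$, and a point $u$ at distance $\rho>0$ from $z$ can be written as
\begin{equation}\label{eq:polar}
u=z\cosh\rho+\varphi_z(u)\sinh\rho
\end{equation}
with a unit vector $\varphi_z(u)\in z^\perp$. Thus the sphere of radius $\rho$ about $z$ is a Euclidean sphere in the affine hyperplane $\langle\cdot,z\rangle=\cosh\rho$. It is also clear from \eqref{eq:polar} that points with linearly independent directions are linearly independent in $\RR^{n+1}$.

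The points of an orbit are separated by a fixed positive distance. Comparing volumes, we get
\begin{equation}\label{eq:packing}
\#\{u\in\wbar:d(u,x)\le D\}\ll\e^{mD}
\end{equation}
uniformly for $x\in\HH^n$ and $D\ge0$.

\begin{lem}\label{lem:angle}
Let $t>c\ge1$ and $0\le D\le t$. Suppose that the distances from $p\in\HH^n$ to $u$ and to $u'$ lie in $[t-c,t+c]$, and that the angle between $\varphi_p(u)$ and $\varphi_p(u')$ is at most $c\,\e^{D-t}$. Let $x$ be the point at distance $D$ from $u$ on the ray from $u$ through $p$. Then
\begin{equation}
d(x,u')\le D+3c,\qquad d(u,u')\le 2D+3c.
\end{equation}
\end{lem}

\begin{proof}
Let $y$ and $y'$ be the points at distance $t-D$ from $p$ on the rays towards $u$ and $u'$. They are joined by a circular arc of length at most $c\,\e^{D-t}\sinh(t-D)\le c$. Moreover $d(x,y)\le c$ and $d(y',u')\le D+c$. Now apply the triangle inequality.
\end{proof}

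By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index, and $\wbar$ is a finite union of orbits of that subgroup. So it suffices to prove Theorem \ref{th:main} for torsion-free lattices. \emph{From now until the Appendix, $\Gamma$ is assumed to be torsion-free.} In particular it acts freely on $\HH^n$.

\section{Integral points on conics}\label{sec:conics}

The \emph{size} of an algebraic integer is the largest absolute value of its conjugates. The size of a vector or matrix of algebraic integers is the largest size of an entry. We write $\scrO_k$ for the ring of integers of a number field $k$.

\begin{lem}\label{lem:divisors}
Let $F$ be a number field of degree at most $d$, let $H\ge2$, and let $\kappa\in\scrO_F\setminus\{0\}$ have size at most $H$. Then $\kappa$ has $O(H^\eps)$ divisors in $\scrO_F$ of size at most $H$. The implied constant depends only on $d$ and $\eps$.
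\end{lem}

\begin{proof}
Let $N\le H^d$ be the absolute value of the norm of $\kappa$. At most $d$ prime ideals lie above a rational prime, and each divides $\kappa$ to a power no larger than the exponent of that prime in $N$. So $(\kappa)$ has at most $\tau(N)^d\ll H^\eps$ ideal divisors, where $\tau$ is the divisor function.

It remains to count the generators $\alpha$ of a given ideal that have size at most $H$. Since the norm of $\alpha$ is a nonzero integer, its conjugates have absolute values in $[H^{1-d},H]$. The vector of the logarithms of these absolute values therefore lies in one of $O((\log H)^d)$ unit cubes. The quotient of two generators belonging to the same cube is a unit of size at most $\e$. There are only finitely many algebraic integers of degree at most $d$ and size at most $\e$, and the lemma follows.
\end{proof}

By a \emph{central conic} in $\CC^r$ we mean the image of the curve $xy=1$ under an injective affine map $\CC^2\to\CC^r$. The complexification of a real ellipse is an example. The next bound is uniform in the conic.

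\begin{lem}\label{lem:conic}
Let $k\subset\CC$ be a number field and $H\ge2$. A central conic in $\CC^r$ contains $O(H^\eps)$ points of $\scrO_k^r$ of size at most $H$. The implied constant depends only on $k$ and $\eps$.
\end{lem}

\begin{proof}
The projection to some pair of coordinates is injective on the plane of the conic, so we may assume $r=2$. We may also assume that there are at least five points. The conic is irreducible, so by B\'ezout's theorem it is the only conic through these five. By Cramer's rule it has an equation
\begin{equation}
f(x,y)=ax^2+bxy+cy^2+dx+ey+g=0
\end{equation}
with coefficients in $\scrO_k$ of size $H^{O(1)}$. As the conic is central, $\Delta:=b^2-4ac\ne0$. After a substitution $y\mapsto y+jx$ with $j\in\{0,1,2\}$ we also have $a\ne0$. Put
\begin{equation}
X:=2ax+by+d,\qquad Y:=\Delta y+bd-2ae,\qquad\kappa:=(bd-2ae)^2+\Delta(4ag-d^2).
\end{equation}
Then $4a\Delta f=\Delta X^2-Y^2+\kappa$, and the equation becomes
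\begin{equation}
(Y-\sqrt\Delta\,X)(Y+\sqrt\Delta\,X)=\kappa .
\end{equation}
Irreducibility gives $\kappa\ne0$. At each of our points, the first factor is a divisor of $\kappa$ of size $H^{O(1)}$ in the ring of integers of $k(\sqrt\Delta)$. It determines the second factor, hence $X$ and $Y$, hence the point. Lemma \ref{lem:divisors} completes the proof.
\end{proof}

\section{Lattice points on circles}\label{sec:circles}

To apply Lemma \ref{lem:conic} we need a model of $(\Gamma,z,w)$ over a number field. We use two classical results.
\begin{enumerate}[label=(R\arabic*),topsep=0.6ex,itemsep=0.7ex]
\item If $n\ge3$, then $\Gamma$ is conjugate in $G$ to a group of matrices with algebraic entries \cite{GR}. For $n=3$ the same is true of the preimage of $\Gamma$ in $\SL(2,\CC)$ \cite[Chapter 3]{MR}.
\item Let $n=2$. A homomorphism $\Gamma\to G$ which takes unipotent elements to unipotent elements, and which is sufficiently close to the inclusion on a finite generating set, is injective with discrete image. The image is cocompact if $\Gamma$ is. See \cite{Weil} for cocompact groups and \cite{Marden} for the general case.
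\end{enumerate}
For $n\ge3$ we conjugate $\Gamma$ as in (R1), moving $z$ and $w$ accordingly. Let $A\subset\RR$ be the ring generated by the matrix entries of $\Gamma$ and the coordinates of $z$ and $w$. It is finitely generated, because $\Gamma$ is. A ring homomorphism defined on $A$ is applied entrywise to vectors and matrices.

\begin{lem}\label{lem:model}
There are a number field $k\subset\RR$, a ring homomorphism $\psi:A\to k$ and a constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\psi(z),\psi(w)\in\HH^n$, and $\psi$ maps $\Gamma$ isomorphically onto a discrete subgroup of $G$.
\item[(ii)] For each $t\ge1$ there is a positive integer $q_t$ such that $q_t\psi(\gamma)$ is integral and of size at most $\e^{Ct}$ for all $\gamma\in\Gamma$ with $d(\gamma o,o)\le t$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $A=\ZZ[a_1,\dots,a_r]$, where the $a_i$ are the coordinates of $z,w$ and the entries of a finite symmetric generating set of $\Gamma$. The ideal of rational polynomials vanishing at $(a_1,\dots,a_r)$ is finitely generated. By Tarski's transfer principle, every neighborhood of this point contains a common zero $(a_1',\dots,a_r')$ of the ideal with real algebraic coordinates. Set $\psi(a_i):=a_i'$.

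The identities which say that $\gamma$ preserves $\langle\cdot,\cdot\rangle$, and that $\langle z,z\rangle=\langle w,w\rangle=1$, are preserved by $\psi$. If the neighborhood is small, it follows that $\psi(\Gamma)\subset G$ and $\psi(z),\psi(w)\in\HH^n$. For a small neighborhood $\psi$ also fixes each algebraic $a_i$, since $a_i$ is an isolated root of its minimal polynomial. This proves (i) for $n\ge3$. The unipotent elements of $G$ satisfy $(\gamma-1)^3=0$, and this identity is preserved as well. So (R2) proves (i) for $n=2$.

For (ii), choose a $\Gamma$-invariant family of disjoint open horoballs whose complement $Y$ contains $o$ and has compact quotient. The family is empty if $\Gamma$ is cocompact. It falls into finitely many orbits, with representatives $B_i$. The stabilizer of $B_i$ contains a group $U_i\cong\ZZ^m$ of unipotent elements acting cocompactly on $\partial B_i$.

Let $d(\gamma o,o)\le t$. On the geodesic from $o$ to $\gamma o$, mark the endpoints of every excursion into a horoball that has length at least $1$, and subdivide the remaining arcs at points of $Y$. This gives consecutive points $o=y_0,y_1,\dots,y_L=\gamma o$ of $Y$, with $L\ll t$, such that for each $l$ either $d_l:=d(y_{l-1},y_l)\le3$, or $y_{l-1}$ and $y_l$ lie on the boundary of the same horoball. Choose $g_l\in\Gamma$ with $d(g_lo,y_l)\ll1$, $g_0=1$ and $g_L=\gamma$. Then $\gamma$ is the product of the elements $h_l:=g_{l-1}^{-1}g_l$.

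In the first case $h_l$ belongs to a fixed finite set. In the second case, let the horoball be $gB_i$. The points $y_{l-1}$ and $y_l$ are within bounded distance of $gU_io$. Hence
\begin{equation}
h_l=\alpha\,v_1^{n_1}\cdots v_m^{n_m}\,\alpha',\qquad|n_j|\ll\e^{d_l/2},
\end{equation}
where $\alpha,\alpha'$ belong to a fixed finite set and $v_1,\dots,v_m$ is a fixed basis of $U_i$. For $v=\psi(v_j)$ and every integer $\nu$ we have $v^\nu=1+\nu(v-1)+\binom\nu2(v-1)^2$. In both cases, therefore, $q\psi(h_l)$ is integral of size $\e^{O(1+d_l)}$, for a fixed positive integer $q$. Since $\sum_ld_l\le t$, the matrix $q^L\psi(\gamma)$ is integral of size $\e^{O(t)}$. We take $q_t=q^{L_t}$, where $L_t\ll t$ is an upper bound for $L$.
\end{proof}

\begin{prop}\label{prop:circles}
Let $t\ge1$, let $u_1,\dots,u_m\in\wbar$ be linearly independent, and let $\rho_1,\dots,\rho_m\le t$. Then
\begin{equation}\label{eq:circles}
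\#\{p\in\zbar : d(p,u_j)=\rho_j\ \text{for}\ j=1,\dots,m\}\ll\e^{\eps t},
\end{equation}
where $\zbar:=\Gamma z$. The bound is uniform in the $u_j$ and the $\rho_j$.
\end{prop}

\begin{proof}
Translating by an element of $\Gamma$, we may assume $u_1=w$. Let $\scrP$ be the set in \eqref{eq:circles}. Its points have the form $\gamma z$ with $d(\gamma o,o)\le t+O(1)$. They satisfy the $n-1$ independent linear equations $\langle p,u_j\rangle=\cosh\rho_j$, so they lie in an affine plane of $\RR^{n+1}$. This property is expressed by the vanishing of $3\times3$ minors of differences of points, and is therefore inherited by $\psi(\scrP)$. Likewise $\langle\psi(p),\psi(w)\rangle$ is constant on $\scrP$, so $\psi(\scrP)$ lies on a sphere about $\psi(w)$.

By Lemma \ref{lem:model}(i), the group $\psi(\Gamma)$ is discrete and torsion-free, so it acts freely. Since $\psi(\gamma z)=\psi(\gamma)\psi(z)$, the map $\psi$ is injective on $\scrP$. If $\#\scrP\ge3$, it follows that $\psi(\scrP)$ lies on a Euclidean circle of positive radius, and hence on a central conic. By Lemma \ref{lem:model}(ii), a single dilation takes $\psi(\scrP)$ to a set of points of $\scrO_k^{n+1}$ of size $\e^{O(t)}$. Lemma \ref{lem:conic} gives the claim.
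\end{proof}

\begin{remark}\label{rem:shells}
Suppose that the entries of $\Gamma$ and the coordinates of $z,w$ are algebraic. Then we may take $\psi$ to be the identity. If $\rho\ne\rho'$ are distances from $z$ to $\wbar$, both at most $t$, then an integer multiple of $\cosh\rho-\cosh\rho'$ is a nonzero element of $\scrO_k$ of size $\e^{O(t)}$, with multiplier $\e^{O(t)}$. Its norm is at least $1$ in absolute value, so $|\rho-\rho'|\ge\e^{-C't}$ for some constant $C'$ and all $t\ge1$. The bounds for $r(t)$ in the introduction thus hold for all orbit points with $t-\e^{-C't}<d(u,z)\le t$.
\end{remark}

\section{Clusters of directions}\label{sec:clusters}

Proposition \ref{prop:circles} requires independent points. The nearest neighbors in a set of directions need not be independent, since at small scales the set may follow a subspace. We therefore choose each new point of a tuple at the first scale at which the set branches enough to leave the span of the earlier points. The lemma below shows that this costs nothing in the exponent. For $0\le D_1\le\dots\le D_{m-1}$ we write
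\begin{equation}\label{eq:W}
W:=\exp\big(m(D_1+\dots+D_{m-1})+mD_{m-1}\big).
\end{equation}

\begin{lem}\label{lem:clusters}
Let $m\ge2$, $K\ge1$ and $0<\eps<1$. There is a constant $c$ such that the following holds for all large $t$. Let $\scrD$ be a multiset in $[0,1)^m$ with at most $K$ points in any cube of side $\e^{-t}$, and with $\#\scrD\ge\e^{(m-1)t}$. Then there are $0\le D_1\le\dots\le D_{m-1}\le t$ such that $\scrD$ contains at least
\begin{equation}\label{eq:clusters}
\e^{-(m^2+\eps)t}\,(\#\scrD)^{m+1}\,W
\end{equation}
affinely independent tuples $(x_0,\dots,x_{m-1})$ with $|x_j-x_0|\le c\,\e^{D_j-t}$ for $j=1,\dots,m-1$.
\end{lem}

\begin{proof}
Let $b\ge2$ be an integer and $J:=\lfloor t/\log b\rfloor$. For $0\le i\le J$, call the half-open $b$-adic cubes of side $b^{i-J}$ the cubes of \emph{level} $i$. A cube of level $i\ge1$ has $b^m$ \emph{children} of level $i-1$. There is a constant $C_0\ge1$, depending only on $m$, such that an affine subspace of dimension $j-1$ meets at most $C_0b^{j-1}$ children of any cube. Put $\Lambda:=2+2m\log_2b$, and fix $b$ so large that $(2C_0\Lambda)^{m+1}\le b^{\eps/2}$. Then
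\begin{equation}\label{eq:b}
(2C_0\Lambda)^{(m+1)J}\le\e^{\eps t/2}.
\end{equation}
Implied constants in this proof may depend on $b$ and $K$.

\emph{Step 1: uniform branching.} A cube of level $0$ contains $O(1)$ points of $\scrD$, of which we keep one. Now treat the levels $i=1,\dots,J$ in turn. Sort the occupied cubes of level $i$ by the dyadic range $[2^\nu,2^{\nu+1})$ containing their number of occupied children. Keep the class with the most points, and in each cube of that class keep exactly $N_i:=2^\nu$ occupied children. At each stage all occupied children contain equally many points, so at least a proportion $1/\Lambda$ of the points survives. We end with a subset $\scrD'$ in which each occupied cube of level $i$ has exactly $N_i$ occupied children, and
\begin{equation}\label{eq:Dprime}
\#\scrD'=N_1\cdots N_J\gg\Lambda^{-J}\,\#\scrD .
\end{equation}

\emph{Step 2: choice of scales.} For $1\le j\le m-1$, let $i_j$ be the least level $i$ with $N_i\ge2C_0b^{j-1}$. Such a level exists. Otherwise \eqref{eq:b} and \eqref{eq:Dprime} would give $\#\scrD\ll\e^{(m-2+\eps/2)t}$, contrary to our assumption. We have $i_0:=0<i_1\le\dots\le i_{m-1}$. Put $D_j:=i_j\log b$. A cube of level $i_j$ has diameter at most $c\,\e^{D_j-t}$, with $c:=b\sqrt m$.

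Choose $x_0\in\scrD'$ freely. Given affinely independent $x_0,\dots,x_{j-1}$, their affine span meets at most half of the occupied children of the cube of level $i_j$ containing $x_0$. So that cube offers at least $\frac12N_1\cdots N_{i_j}$ choices for $x_j$ outside the span. Write $a_i:=b^m/N_i\ge1$ and $\nu(i):=\#\{j\ge1:i_j\ge i\}$. The number of tuples obtained is at least
\begin{equation}\label{eq:tuples}
2^{1-m}\,\#\scrD'\prod_{j=1}^{m-1}N_1\cdots N_{i_j}=2^{1-m}\,\#\scrD'\;W\prod_{i=1}^{i_{m-1}}b^{-m}a_i^{-\nu(i)} .
\end{equation}

\emph{Step 3: the product.} Suppose $i_{j-1}<i<i_j$. Then $\nu(i)=m-j$. By the minimality of $i_j$ we have $2C_0a_i>b^{m-j+1}$. Since $j(m-j+1)\ge m$, this gives $b^m\le(2C_0a_i)^j$, and hence
\begin{equation}
b^{-m}a_i^{-\nu(i)}\ge(2C_0)^{-m}a_i^{-m}.
\end{equation}
At each of the at most $m-1$ remaining levels $i=i_j$, the factor is at least $b^{-m}a_i^{-m}$. Finally, $a_1\cdots a_J=b^{mJ}/\#\scrD'\le\e^{mt}/\#\scrD'$. So \eqref{eq:tuples} is
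\begin{equation}
\gg(2C_0)^{-mJ}\,\e^{-m^2t}\,(\#\scrD')^{m+1}\,W .
\end{equation}
By \eqref{eq:b} and \eqref{eq:Dprime}, it exceeds \eqref{eq:clusters} when $t$ is large.
\end{proof}

\section{Moments of distance multiplicities}\label{sec:distances}

Let $n\ge3$, let $t$ be large, and let $\scrR\subset(t-1,t]$ be a finite nonempty set of radii. Put
\begin{equation}
\scrS:=\{u\in\wbar:d(u,z)\in\scrR\}.
\end{equation}
We first bound the correlations of the directions of $\scrS$ from above.

\begin{lem}\label{lem:upper}
Fix $c\ge1$, and let $0\le D_1\le\dots\le D_{m-1}\le t$. Consider the linearly independent tuples $(u_0,\dots,u_{m-1})\in\scrS^m$ for which the angle between $\varphi_z(u_0)$ and $\varphi_z(u_j)$ is at most $c\,\e^{D_j-t}$ for $j=1,\dots,m-1$. Their number is
\begin{equation}
\ll\e^{\eps t}\,(\#\scrR)^m\,W .
\end{equation}
\end{lem}

\begin{proof}
Write $u_0=\gamma w$, and put $p:=\gamma^{-1}z$ and $u_j':=\gamma^{-1}u_j$. Since $\Gamma$ acts freely, $p$ determines $\gamma$. So the tuple is determined by $p$ together with its \emph{shape} $(u_1',\dots,u_{m-1}')$.

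We count the shapes that can occur. Let $x_j$ be the point at distance $D_j$ from $w$ on the ray through $p$. By Lemma \ref{lem:angle}, $d(x_j,u_j')\le D_j+3c$. Cover the sphere of directions at $w$ by $O(\e^{mD_{m-1}})$ caps of radius $\e^{-D_{m-1}}$. A cap containing $\varphi_w(p)$ determines every $x_j$ up to a bounded distance. By \eqref{eq:packing} it leaves $O(\e^{mD_j})$ possibilities for $u_j'$. Hence there are $O(W)$ shapes.

For a given shape, the points $w,u_1',\dots,u_{m-1}'$ of $\wbar$ are linearly independent, and their distances from $p\in\zbar$ belong to $\scrR$. There are $(\#\scrR)^m$ choices for these distances. For each choice, Proposition \ref{prop:circles} leaves $O(\e^{\eps t})$ possibilities for $p$.
\end{proof}

\begin{thm}\label{th:large}
Uniformly in $t$ and $\scrR$,
\begin{equation}\label{eq:large}
\bigg(\sum_{\rho\in\scrR}r(\rho)\bigg)^n\ll\e^{((n-1)^2+\eps)t}\,(\#\scrR)^{n-1}.
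\end{equation}
\end{thm}

\begin{proof}
The sum on the left is $\#\scrS$. Project the unit sphere of $z^\perp$ radially onto the boundary of a cube centered at $0$. One of the $2n$ faces receives at least $\#\scrS/2n$ of the directions of $\scrS$, counted with multiplicity. Map this face affinely into $[0,1)^m$, and let $\scrD$ be the resulting multiset. On the relevant part of the sphere the identification is bi-Lipschitz. Affinely independent points of $\scrD$ come from linearly independent directions, and hence from linearly independent points of $\scrS$.

By Lemma \ref{lem:angle} with $D=0$ and \eqref{eq:packing}, a cube of side $\e^{-t}$ contains $O(1)$ points of $\scrD$. If $\#\scrD<\e^{(m-1)t}$, then \eqref{eq:large} holds because $(m-1)(m+1)<m^2$. Otherwise Lemmas \ref{lem:clusters} and \ref{lem:upper} give
\begin{equation}
\e^{-(m^2+\eps)t}\,(\#\scrD)^{m+1}\,W\ll\e^{\eps t}\,(\#\scrR)^m\,W .
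\end{equation}
The factor $W$ cancels, and \eqref{eq:large} follows since $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $n=2$, Proposition \ref{prop:circles} with the roles of $z$ and $w$ exchanged says that $r(\rho)\ll\e^{\eps\rho}$. Together with \eqref{eq:packing}, this gives \eqref{eq:main} for all $\beta\ge1$.

Let $n\ge3$. For $h=1,2,4,\dots$, apply Theorem \ref{th:large} to the set $\scrR_h$ of all $\rho\in(t-1,t]$ with $h\le r(\rho)<2h$. The left-hand side of \eqref{eq:large} is at least $(h\,\#\scrR_h)^n$, so
\begin{equation}
h^n\,\#\scrR_h\ll\e^{((n-1)^2+\eps)t}.
\end{equation}
By \eqref{eq:packing}, only $O(t)$ of these sets are nonempty. Sum over $h$, and then over unit intervals of radii. Since $(n-1)^2=(n-2)n+1$, we obtain \eqref{eq:main} for $\beta=n$. The case $\beta=1$ is \eqref{eq:packing}. The exponent in \eqref{eq:main} is an affine function of $\beta$, so H\"older's inequality gives the remaining cases.
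\end{proof}

\section{Moments of length multiplicities}\label{sec:lengths}

Now let $n\in\{2,3\}$, and let $\Gamma$ be cocompact. Oriented closed geodesics correspond to nontrivial conjugacy classes in $\Gamma$. We write $\ell(\gamma)$ for the translation length of $\gamma$. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\SL(2,\RR)$ or $\SL(2,\CC)$, and let $A$ now denote the ring generated by its entries.

The proof of Lemma \ref{lem:model} applies to this realization too. For $n=2$ we specialize the entries as before and use (R2). For $n=3$ we conjugate as in (R1) and take $\psi$ to be the identity. In both cases we obtain a number field $k\subset\CC$ and a ring homomorphism $\psi:A\to k$ which induces an isomorphism of $\Gamma$ onto a cocompact lattice. The bound in Lemma \ref{lem:model}(ii) holds for $\widetilde\Gamma$, because $\gamma$ is a product of $O(t)$ factors from a fixed finite set.

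\begin{lem}\label{lem:traces}
Let $t\ge1$, $\sigma\in\Gamma\setminus\{1\}$ and $\ell,\ell'>0$. The number of $\gamma\in\Gamma$ with
\begin{equation}
\ell(\gamma)=\ell,\qquad\ell(\gamma\sigma)=\ell',\qquad d(\gamma o,o)\le t,\qquad d(\gamma\sigma o,o)\le t
\end{equation}
is $O(\e^{\eps t})$, uniformly in $\sigma$, $\ell$ and $\ell'$.
\end{lem}

\begin{proof}
Fix a lift of $\sigma$ to $\widetilde\Gamma$, and count lifts of $\gamma$. We first show that $\tr\gamma$ takes $O(\e^{\eps t})$ values. For $n=2$ it equals $\pm2\cosh(\ell/2)$. For $n=3$ it lies on the ellipse
\begin{equation}
\big\{2\cosh\tfrac{\ell+\i\theta}{2}:\theta\in\RR\big\}\subset\CC .
\end{equation}
The points $q_t(\tr\gamma,\overline{\tr\gamma})\in\CC^2$ therefore lie on a central conic. They are integral over the compositum of $k$ and its complex conjugate, and have size $\e^{O(t)}$. So Lemma \ref{lem:conic} gives the claim. The same argument applies to $\tr(\gamma\sigma)$.

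Now fix the values of $\tr\gamma$ and $\tr(\gamma\sigma)$. This fixes $\tr g$ and $\tr(g\psi(\sigma))$, where $g:=\psi(\gamma)$. The element $\psi(\sigma)$ is a nontrivial element of a torsion-free cocompact lattice, so it is loxodromic. In a suitable basis it is diagonal with distinct eigenvalues. In that basis the two traces determine the diagonal entries $g_{11}$ and $g_{22}$, and the other entries satisfy
\begin{equation}\label{eq:offdiag}
g_{12}\,g_{21}=g_{11}\,g_{22}-1 .
\end{equation}
If the right-hand side is nonzero, then $g$ lies on a central conic in the space of $2\times2$ matrices. Lemma \ref{lem:conic}, applied to $q_tg$ in the original basis, leaves $O(\e^{\eps t})$ possibilities. If it is zero, then $g$ fixes one of the two fixed points of $\psi(\sigma)$. In a discrete group, an element that fixes one fixed point of a loxodromic element fixes both. So $g$ is diagonal, and there is at most one possibility. Finally, $g$ determines $\gamma$ as an element of $\Gamma$.
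\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lengths}]
Let $t$ be large, and let $\scrR\subset(t-1,t]$ be a finite nonempty set. In each conjugacy class with length in $\scrR$, choose one element whose axis passes within the diameter of $\Gamma\backslash\HH^n$ of $o$. Let $\scrS$ be the set of chosen elements. Then $\#\scrS=\sum_{\ell\in\scrR}\mu(\ell)$, and $d(\gamma o,o)=t+O(1)$ for $\gamma\in\scrS$. In particular $\#\scrS\ll\e^{mt}$ by \eqref{eq:packing}. We claim that
\begin{equation}\label{eq:largelengths}
(\#\scrS)^3\ll\e^{(2m+\eps)t}\,(\#\scrR)^2 .
\end{equation}

We may assume $\#\scrS\ge2$. Define $D\in[0,t]$ by $\e^{mD}=\max(1,\e^{mt}/\#\scrS)$. Partition the sphere of directions at $o$ into at most $\frac12\#\scrS$ cells of diameter $O((\#\scrS)^{-1/m})$, which is $O(\e^{D-t})$. For at least half of the elements $\gamma\in\scrS$ there is then another element $\gamma'\in\scrS$ such that $\varphi_o(\gamma o)$ and $\varphi_o(\gamma'o)$ lie in the same cell.

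By Lemma \ref{lem:angle}, the element $\sigma:=\gamma^{-1}\gamma'\ne1$ satisfies $d(\sigma o,o)\le2D+O(1)$. By \eqref{eq:packing} there are $O(\e^{2mD})$ such elements. For each of them, and each of the $(\#\scrR)^2$ choices of $\ell(\gamma)$ and $\ell(\gamma')$, Lemma \ref{lem:traces} leaves $O(\e^{\eps t})$ possibilities for $\gamma$. Hence
\begin{equation}
\#\scrS\ll\e^{\eps t}\,\e^{2mD}\,(\#\scrR)^2\ll\e^{\eps t}\Big(\frac{\e^{mt}}{\#\scrS}\Big)^2(\#\scrR)^2,
\end{equation}
which is \eqref{eq:largelengths}.

Take for $\scrR$ the set of $\ell\in(t-1,t]$ with $h\le\mu(\ell)<2h$. Then \eqref{eq:largelengths} gives $h^3\,\#\scrR\ll\e^{(2m+\eps)t}$. Summing over the $O(t)$ dyadic values of $h$, and over unit intervals, proves \eqref{eq:lengths} for $\beta=3$. The case $\beta=1$ follows from the bound $\#\scrS\ll\e^{mt}$, and H\"older's inequality gives the rest.
\end{proof}

\appendix
\section{Arithmetic lattices}

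We recall the standard examples which show that the exponents in \eqref{eq:main} and \eqref{eq:lengths} cannot be lowered. In both cases we use H\"older's inequality in the form
\begin{equation}\label{eq:holder}
\sum_{j=1}^V r_j^\beta\ge V^{1-\beta}\bigg(\sum_{j=1}^V r_j\bigg)^\beta\qquad(r_j\ge0,\ \beta\ge1).
\end{equation}

Let $k\subset\RR$ be a totally real number field. Let $Q$ be a symmetric bilinear form on $\scrO_k^{n+1}$, with values in $\scrO_k$, which has signature $(1,n)$ and whose other Galois conjugates are definite. The case $k=\QQ$ is included. Identify $Q$ with $\langle\cdot,\cdot\rangle$ over $\RR$. The automorphisms of $(\scrO_k^{n+1},Q)$ that lie in $G$ form a lattice $\Gamma$. Let $z,w\in\HH^n$ be real multiples of vectors $z_0,w_0\in\scrO_k^{n+1}$. Then $\cosh d(z,\gamma w)$ is a fixed multiple of the algebraic integer $Q(z_0,\gamma w_0)$. The other conjugates of this number are bounded independently of $\gamma$, by the Cauchy--Schwarz inequality. A unit interval contains only $O(1)$ such numbers, since their differences are elements of $\scrO_k$ of bounded size. So there are $O(\e^t)$ distinct distances up to $t$. Now \eqref{eq:LP} and \eqref{eq:holder} give \eqref{eq:lower}.

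Next let $n\in\{2,3\}$, and let $\Gamma$ be a torsion-free cocompact lattice derived from a quaternion algebra \cite[Chapter 8]{MR}. Its traces are integers of a fixed number field. Under every embedding other than the identity and its complex conjugate, they are mapped into $[-2,2]$. As before, a unit ball in $\RR$ or $\CC$ contains $O(1)$ traces. An element of length at most $t$ has $|\tr\gamma|\le2\cosh(t/2)$, so there are $O(\e^{(n-1)t/2})$ distinct lengths up to $t$. By the prime geodesic theorem there are $\gg\e^{(n-1)t}/t$ closed geodesics in this range. Thus \eqref{eq:holder} yields
\begin{equation}
\sum_{\ell\le t}\mu(\ell)^\beta\gg t^{-\beta}\,\e^{\frac12(n-1)(\beta+1)t}.
\end{equation}

\end{document}
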